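\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{observation}{Observation}

\newcommand{\JIS}{\textsc{Job Interval Selection}}
\newcommand{\CJIS}{\textsc{Capacitated Job Interval Selection}}
\newcommand{\FP}{\textsc{Free Placement}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
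\newcommand{\Sets}{\mathcal{S}}
\newcommand{\optprob}[3]{\begin{quote}#1\\\textbf{Input:} #2\\\textbf{Task:} #3\end{quote}}

\title{Capacitated Interval Scheduling\\Has No Constant-Factor Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\paragraph{Abstract.}
\JIS{} asks for a heaviest set of disjoint intervals that contains at most one interval per job, that is, for a colorful independent set in an interval graph. In resource allocation, the intervals also have demands and may overlap as far as a time-varying capacity permits. The resulting problem is known as unsplittable flow on a path with bag constraints, and includes unsplittable flow with time windows. It has constant-factor approximations if the capacity is constant, if each job has only one interval, or if all weights are equal. In general, its approximability was known only to lie between APX-hardness and $O(\log n/\log\log n)$. We improve both bounds:
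\begin{enumerate}
\item Approximating the problem within any constant factor is NP-hard, even if each job has a fixed length and demand and may be executed at any time. Unless NP has quasi-polynomial-time algorithms, the best possible ratio is at least $(\log\log\log n)^{1-o(1)}$.
\item There is a deterministic polynomial-time $O(\log\log n)$-approximation. For the linear program that it rounds, this is optimal up to a factor of $O(\log\log\log n)$.
\end{enumerate}}

\section{Introduction}

In \JIS{} \citep{Spi99}, each job comes with several possible execution intervals, and one machine is to execute a most valuable set of jobs. \citet{BMNW15} view the jobs as colors and a schedule as a \emph{colorful} independent set in an interval graph, that is, as an independent set in which no color repeats. One of the applications behind their work is resource allocation. There, a job typically needs only part of the resource, and the available amount may change over time. This leads to the following problem.

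\optprob{\CJIS{}}{A capacity function $\cp\colon[\tau]\to\mathbb N$ and a set~$V$ of $n$~intervals, where each $v\in V$ occupies a set $I(v)\subseteq[\tau]$ of consecutive time slots and has a demand $d(v)\in\mathbb N$, a weight $w(v)\ge0$, and a color $\col(v)$.}{Find a colorful set $Z\subseteq V$ of maximum weight that is \emph{feasible}, that is, $\sum_{v\in Z:\,t\in I(v)}d(v)\le\cp(t)$ for all $t\in[\tau]$.}

\noindent The problem is also called \emph{unsplittable flow on a path with bag constraints}. If the intervals of each job are all placements of a fixed length, demand, and weight within a time window, then it is called \emph{unsplittable flow on a path with time windows}. Our hardness results hold even if every window is the whole time horizon:

\optprob{\FP{}}{A capacity function $\cp\colon[\tau]\to\mathbb N$ and a set of jobs, each with a length, a demand, and a weight.}{Select jobs of maximum total weight and place each of them on an interval of its length so that the resulting set is feasible.}

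\noindent On their own, colors cost at most a factor of two in the approximation ratio, and capacities cost only a factor of $1+\varepsilon$. It has remained open whether their combination has a constant-factor approximation. We show that it does not, unless P${}={}$NP, and we improve the best known ratio exponentially.

\subsection{Known Results}

\paragraph{Results for constant capacity.}
Unweighted \JIS{} is APX-hard \citep{Spi99} and approximable within $e/(e-1)+\varepsilon$ \citep{COR06}. It is fixed-parameter tractable with respect to the solution size \citep{BMNW15}. For its special case with time windows, the ratio has recently been lowered to $4/3+\varepsilon$ \citep{AGTW26} and then to $12/11+\varepsilon$ \citep{CKK26}. For arbitrary weights, \citet{BBFNS01} give ratio~2, and ratio~5 for arbitrary demands under a constant capacity.

\paragraph{Results for one interval per job.}
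Without colors, \CJIS{} is unsplittable flow on a path. \citet{BSW14} gave the first constant-factor approximation for it, and \citet{GMW22} gave a polynomial-time approximation scheme.

\paragraph{Results for the general problem.}
\citet{CCGRS14} obtained ratio $O(\log n)$. \citet{GIU15} improved this to $O(\log n/\log\log n)$ and obtained a constant ratio for unit weights. For time windows, \citet{AGHTW25} proved APX-hardness and gave a quasi-polynomial-time $(2+\varepsilon)$-approximation that may exceed the capacities slightly. \citet[Section~1.2]{AGTW26} summarize these bounds, and we know of no stronger ones.

\subsection{Our Results}

\paragraph{Hardness.}
We show that \FP{} has no constant-factor approximation unless P${}={}$NP (Theorem~\ref{thm:hard}). The proof reformulates the problem as a colorful independent set problem in trees. It then nests a covering problem into itself, so that the price of choosing a set on one level is the loss of jobs on all lower levels.

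\paragraph{Approximation.}
We give an $O(\log\log n)$-approximation for \CJIS{} (Theorem~\ref{thm:approx}). The main step splits the intervals of large demand into $O(\log\log n)$ classes, on each of which the conflicts are sparse with respect to a fractional solution. We also show that the underlying linear program has integrality gap $\Omega(\log\log n/\log\log\log n)$ (Proposition~\ref{prop:gap}).

\begin{table}[t]
\centering\small
\caption{Polynomial-time approximability for arbitrary weights. The bounds hold both for explicitly listed intervals and for time windows.}
\label{tab:results}
\begin{tabular}{lll}
\toprule
&Previously&This work\\
\midrule
lower bound&APX-hard&every constant (Theorem~\ref{thm:hard}(i))\\
&&$(\log\log\log n)^{1-o(1)}$ (Theorem~\ref{thm:hard}(ii))\\
\addlinespace
upper bound&$O(\log n/\log\log n)$&$O(\log\log n)$ (Theorem~\ref{thm:approx})\\
\bottomrule
\end{tabular}
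\end{table}

\medskip\noindent Table~\ref{tab:results} compares the old and the new bounds. The new ones are still one logarithm apart.

\paragraph{Organization of this Work.}
Section~\ref{sec:prelim} fixes notation and states the known results that we use. Section~\ref{sec:models} relates capacities to colorful independent sets of rectangles and in trees. Section~\ref{sec:hard} contains the hardness result and Section~\ref{sec:approx} the algorithm. Open questions follow in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}

We write $[k]:=\{1,\dots,k\}$ and take logarithms to base two. For a vector~$x$ and a set~$U$ of indices, $x(U):=\sum_{v\in U}x_v$. The first and the last slot of an interval~$v$ are $v_s$ and~$v_e$. For \FP{}, $n$~is the total number of placements of all jobs. The root of a tree has depth zero.

\paragraph{Label Cover.}
A \textsc{Label Cover} instance consists of a bipartite graph $(U\cup W,E)$ without isolated vertices, an integer $r\ge2$, and a map $\pi_e\colon[r]\to[r]$ for each edge~$e$. A labeling $\ell\colon U\cup W\to[r]$ \emph{satisfies} the edge $e=(u,u')\in U\times W$ if $\pi_e(\ell(u))=\ell(u')$. The PCP theorem and parallel repetition give the following.

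\begin{lemma}[\citealp{ALMSS98,Raz98}]\label{lem:lc}
For every $\delta\in(0,1/2)$, a \textsc{3-Sat} formula~$\phi$ of size~$m$ can be transformed in $m^{O(\log(1/\delta))}$~time into a \textsc{Label Cover} instance with $r\le\poly(1/\delta)$ and the following properties. If $\phi$ is satisfiable, then some labeling satisfies all edges. Otherwise, every labeling satisfies at most $\delta|E|$~edges.
\end{lemma}

\paragraph{Local Ratio.}
Our algorithm uses two subroutines based on the local ratio technique.

\begin{lemma}[\citealp{BBFNS01}]\label{lem:uniform}
\CJIS{} with a constant capacity function has a polynomial-time 5-approximation.
\end{lemma}

\noindent The second one is the fractional local ratio rounding of \citet{BHNSS06}. We include its short proof in the form that we need.

\begin{lemma}\label{lem:flr}
Let $G$ be a graph with vertex weights $w\ge0$, and let $x\ge0$ be a vector on its vertices. Assume that the edges can be oriented so that every vertex, together with its out-neighbors, has $x$-value at most~$\Delta$. Then an independent set of weight at least $\sum_vw(v)x_v/(2\Delta)$ can be found in polynomial time.
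\end{lemma}

\begin{proof}
Delete all vertices with $x_v=0$ or $w(v)\le0$, and let $U$ be the remaining set. If $U$ is empty, then return it. Otherwise, counting each edge at its tail gives $\sum_{v\in U}x_v\,x(N[v])\le2\Delta\,x(U)$, where $N[v]$ is the closed neighborhood in~$U$. Hence, some $v\in U$ has $x(N[v])\le2\Delta$. Subtract $w(v)$ from the weights in~$N[v]$, recurse, and add~$v$ to the result if it stays independent. The subtraction lowers the fractional value by at most $2\Delta\,w(v)$. Since the final set meets~$N[v]$, undoing the subtraction raises its weight by at least~$w(v)$. The claim follows by induction.
\end{proof}

\section{Colorful Independent Sets}\label{sec:models}

Capacity constraints involve many intervals at once. This section presents two models in which only pairs are in conflict. We use the first one for the algorithm and the second one for the lower bounds.

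\subsection{From Capacities to Rectangles}

The \emph{bottleneck capacity} of an interval~$v$ is $b(v):=\min_{t\in I(v)}\cp(t)$. We fix a slot $t(v)\in I(v)$ that attains it. We call $v$ \emph{usable} if $d(v)\le b(v)$, and discard all other intervals. A usable interval is \emph{small} if $d(v)\le b(v)/8$ and \emph{large} otherwise. Following \citet{BSW14}, we draw $v$ as a rectangle that is pushed up until it touches the capacity curve:
\[
R(v):=I(v)\times Y(v),\qquad\text{where}\quad Y(v):=\{b(v)-d(v)+1,\dots,b(v)\}.
\]
Up to the constants, the next observation is also theirs.

\begin{observation}\label{obs:rect}\leavevmode
\begin{enumerate}[i)]
\item A set of intervals with pairwise disjoint rectangles is feasible.
\item In a feasible set of large intervals, each point lies in at most 16~rectangles.
\end{enumerate}
\end{observation}

\begin{proof}
(i) For the intervals that contain a slot~$t$, the sets $Y(v)$ are disjoint subsets of $[\cp(t)]$, and $|Y(v)|=d(v)$.

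(ii) Consider the intervals~$v$ with $(t,y)\in R(v)$ and $t(v)\le t$, and let $u$ be one that maximizes $t(u)$. All of them contain the slot~$t(u)$. Hence, those other than~$u$ have total demand at most $b(u)-d(u)<y$. Each has demand more than $b(v)/8\ge y/8$, so there are at most seven besides~$u$. The case $t(v)>t$ is symmetric.
\end{proof}

\subsection{From Trees to Capacities}

\begin{definition}
A \emph{tree instance} is a rooted tree in which some nodes are \emph{candidates}. Each candidate~$z$ has a color, a weight $w(z)$, and a \emph{reach} $a(z)\in[\dep(z)]$. Candidates of the same color have the same depth, weight, and reach.

A set~$Z$ of candidates is \emph{independent} if no $z\in Z$ has a proper ancestor in~$Z$ whose depth is at least~$a(z)$. We write $\opt(\T)$ for the maximum weight of a colorful independent set in the tree instance~$\T$.
\end{definition}

\noindent Thus, selecting a candidate requires the path above it to be kept free up to its reach. We now show that \FP{} can express such instances. The capacity curve will have one tower for each node, standing on the tower of its parent. Higher towers are made narrower, so that a job fits only into the towers of its own color.

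\begin{lemma}\label{lem:embed}
Let $\T$ be a tree instance with $N$~nodes and depth~$D$, and let $B:=N+2$. In time polynomial in $B^{D+1}$ and the size of~$\T$, one can compute a \FP{} instance that has one job per color, with the weight of that color. Its horizon, capacities, and demands are at most $B^{D+1}$, and the following holds.
\begin{enumerate}[i)]
\item The usable intervals of a job correspond one-to-one to the candidates of its color.
\item The intervals of two candidates intersect only if one is an ancestor of the other. Moreover, $B^{a(z)}\le y<B^{\dep(z)+1}$ for all $y\in Y(z)$.
\item A set of candidates is independent if and only if its rectangles are pairwise disjoint, and this holds if and only if it is feasible.
\end{enumerate}
In particular, the instance has optimum $\opt(\T)$.
\end{lemma}

\begin{proof}
Partition the nodes of each depth into groups: one for each color and one for each non-candidate. Number the groups of each depth consecutively from~1. A node of depth~$h$ in group~$j\in[N]$ has \emph{type} $(h,j)$. We order the types lexicographically and give the type $(h,j)$
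\[
\text{the \emph{height} }(j+1)B^h\qquad\text{and the \emph{width} }B^{D-h+1}-j.
\]
Along this order, the heights strictly increase and the widths strictly decrease.

We assign each node~$z$ an interval~$I(z)$ of its width. The root gets the whole horizon. The intervals of the children of~$z$ are placed disjointly in~$I(z)$ so that each is directly preceded and followed by a \emph{private} slot of~$z$, that is, a slot of~$I(z)$ that belongs to no child. For $z$ of depth $h<D$, this needs at most $(N-1)B^{D-h}+1\le B^{D-h+1}-N$ slots and is therefore possible. The capacity of a private slot of~$z$ is the height of~$z$.

For a color of type~$(h,j)$ and reach~$a$, we create a job whose length is the width of~$(h,j)$ and whose demand is
\[
(j+1)B^h-B^a+1>jB^h.
\]

(i) This demand exceeds the heights of all smaller types and is at most the height of~$(h,j)$. Hence, the maximal runs of slots with sufficient capacity are the intervals $I(z)$ of the topmost nodes~$z$ of type at least~$(h,j)$. Such a run is too short for the job unless $z$ has type~$(h,j)$, in which case the job fits exactly.

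(ii) The first claim holds by construction. The second holds since $Y(z)=\{B^{a},\dots,(j+1)B^h\}$ and $j+1<B$.

(iii) By~(ii), an independent set has pairwise disjoint rectangles. By Observation~\ref{obs:rect}(i), this implies feasibility. If a set is not independent, then it contains some~$z$ and a proper ancestor~$z'$ of depth at least~$a(z)$. On a private slot of~$z$, the interval~$z$ leaves $B^{a(z)}-1$ units of capacity, whereas $d(z')>B^{a(z)}$. Thus, the set is infeasible.
\end{proof}

\noindent The construction depends on the exact capacities: after doubling them, all candidates together are feasible. It therefore says nothing against algorithms that use resource augmentation.

\section{Hardness of Approximation}\label{sec:hard}

We first state the main theorem and one consequence. The rest of the section is devoted to its proof.

\begin{theorem}\label{thm:hard}
\FP{}, and hence \CJIS{},
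\begin{enumerate}[i)]
\item is NP-hard to approximate within any constant factor, even if all numbers in the input are polynomially bounded integers, and
\item has no polynomial-time approximation with ratio
\[
o\!\left(\frac{\log\log\log n}{(\log\log\log\log n)^2}\right)
\]
unless $\mathrm{NP}\subseteq\mathrm{DTIME}(m^{O(\log m)})$.
\end{enumerate}
\end{theorem}

\noindent In the edge-wise \emph{union} of two interval graphs, a heaviest colorful independent set can be approximated within a constant factor: the colors form a third interval graph, and the algorithm of \citet{BHNSS06} applies. Edge-wise \emph{intersections} of two interval graphs are the intersection graphs of rectangles. Since our hard instances come from Lemma~\ref{lem:embed}, these behave differently. Moreover, the total weight of the colors that occur in a set is a monotone submodular function. Hence, we also get a lower bound for the problem studied by \citet{ACEW18}.

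\begin{corollary}
It is NP-hard to approximate within any constant factor
\begin{enumerate}[i)]
\item a maximum-weight colorful set of disjoint axis-parallel rectangles, and
\item unsplittable flow on a path with a monotone submodular objective.
\end{enumerate}
\end{corollary}

\noindent For the proof of Theorem~\ref{thm:hard}, fix a \textsc{3-Sat} formula~$\phi$ of size~$m$ and an integer $\Lambda\ge2$, and let $\kappa:=1/(192\Lambda)$. We will create a gap of $\Lambda/14$.

\subsection{A Set System}

The first ingredient is a set system of the kind introduced by \citet{LY94}. For a subset~$S$ of a ground set~$X$, we call $c(S):=|S|/|X|$ its \emph{cost}. The cost $c(\F)$ of a family is the sum of the costs of its members. Families are indexed and may contain a set several times. Part~(ii) of the next lemma says that, for unsatisfiable~$\phi$, a cheap family cannot cover~$X$ evenly, however its sets are weighted.

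\begin{lemma}\label{lem:sets}
In $m^{\poly(\Lambda)}$ time, one can compute a family~$\Sets$ of nonempty subsets of a set~$X$ such that $r:=c(\Sets)$ is an integer with $2\le r\le\poly(\Lambda)$ and the following holds.
\begin{enumerate}[i)]
\item If $\phi$ is satisfiable, then some subfamily $\F^*\subseteq\Sets$ partitions~$X$.
\item If $\phi$ is unsatisfiable, $\F\subseteq\Sets$ has cost at most~$\Lambda$, and $f\colon X\to\mathbb R$ is a nonnegative linear combination of the indicator functions of the sets in~$\F$, then
\[
\bigl(\E\sqrt f\bigr)^2\le(1-\kappa)\,\E f
\]
under the uniform distribution on~$X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:lc} with $\delta:=1/(16\Lambda^2)$ and let $X:=E\times\{0,1\}^r$. For $u\in U$, $u'\in W$, and $\ell\in[r]$, the family~$\Sets$ contains
\[
S_{u,\ell}:=\{(e,\xi): u\in e,\ \xi_{\pi_e(\ell)}=1\}\quad\text{and}\quad S_{u',\ell}:=\{(e,\xi): u'\in e,\ \xi_\ell=0\}.
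\]
Each set of a vertex~$v$ has cost $\deg(v)/(2|E|)$, so $c(\Sets)=r$. For a labeling~$\ell$ that satisfies all edges, the sets $S_{v,\ell(v)}$ partition~$X$. This proves~(i).

For~(ii), let $A_v:=\{\ell:S_{v,\ell}\in\F\}$. The average of $|A_u|+|A_{u'}|$ over all edges $e=(u,u')$ is $2c(\F)\le2\Lambda$. Hence, at least half of the edges have $|A_u|+|A_{u'}|\le4\Lambda$. Call such an edge \emph{good} if $\pi_e(A_u)\cap A_{u'}=\emptyset$ and \emph{bad} otherwise. Labeling each vertex~$v$ with a random element of~$A_v$ (arbitrarily if $A_v=\emptyset$) satisfies a bad edge with probability at least $1/(4\Lambda^2)$. Thus, the fraction of bad edges is at most $4\Lambda^2\delta=1/4$, and at least a quarter of the edges are good.

For an edge~$e$, let $f_e:=f(e,\cdot)$ and $\mu_e:=\E f_e$. Assume that $e$ is good and $\mu_e>0$. After collecting the terms that depend on the same coordinate of~$\xi$, the function~$f_e$ is a sum of at most $4\Lambda$ independent variables. Each of them takes the value zero or some value $\alpha_j\ge0$, both with probability~$1/2$. Since $\sum_j\alpha_j=2\mu_e$, we have
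\[
0\le f_e\le2\mu_e\qquad\text{and}\qquad\operatorname{Var}f_e=\frac14\sum_j\alpha_j^2\ge\frac{\mu_e^2}{4\Lambda}.
\]
The first bound gives $(\sqrt{f_e}+\sqrt{\mu_e})^2\le6\mu_e$. It follows that
\[
2\mu_e-2\sqrt{\mu_e}\;\E\sqrt{f_e}=\E\bigl[(\sqrt{f_e}-\sqrt{\mu_e})^2\bigr]\ge\frac{\operatorname{Var}f_e}{6\mu_e}\ge\frac{\mu_e}{24\Lambda}.
\]
Let $\theta_e:=1-1/(48\Lambda)$ for good edges and $\theta_e:=1$ for all others. By the last inequality and Jensen's inequality, every edge satisfies $\E\sqrt{f_e}\le\theta_e\sqrt{\mu_e}$. The Cauchy--Schwarz inequality now yields
\[
\bigl(\E\sqrt f\bigr)^2\le\E_e[\theta_e^2]\cdot\E_e[\mu_e]\le\Bigl(1-\frac1{4\cdot48\Lambda}\Bigr)\E f.\qedhere
\]
\end{proof}

\subsection{Covering by Sequences of Sets}

Lemma~\ref{lem:sets} yields only a small loss. The second ingredient accumulates this loss over many steps, in the spirit of the hardness proof for \textsc{Group Steiner Tree} by \citet{HK03}. Let $H$ be the least positive integer with
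\[
\sqrt H\,e^{-\kappa H/4}\le1/\Lambda,\qquad\text{so that}\quad H\in O(\Lambda\log\Lambda).
\]

\begin{definition}
A \emph{plan} is a set~$\K$ of sequences over~$\Sets$, of lengths between 1 and~$H$, that is closed under taking nonempty prefixes. A sequence $\sigma=(S_1,\dots,S_h)$ has cost $c(\sigma):=c(S_1)\cdots c(S_h)$, and $c(\K):=\sum_{\sigma\in\K}c(\sigma)$. The plan \emph{covers} $x\in X^H$ if $x\in S_1\times\dots\times S_H$ for some $(S_1,\dots,S_H)\in\K$. We write $\cov(\K)$ for the covered fraction of~$X^H$.
\end{definition}

\noindent If $\phi$ is satisfiable, then the sequences over~$\F^*$ form a plan of cost~$H$ that covers everything. Otherwise, covering even a constant fraction is more expensive by a factor of order~$\Lambda$:

\begin{lemma}\label{lem:plan}
If $\phi$ is unsatisfiable, then every plan~$\K$ satisfies
\[
\cov(\K)\le\frac1\Lambda+\frac{3\,c(\K)}{\Lambda H}.
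\]
\end{lemma}

\begin{proof}
Choose $x=(x_1,\dots,x_H)\in X^H$ uniformly at random. For $h\in[H]$, let $\F_h$ consist of all $S\in\Sets$ for which there is a sequence $(S_1,\dots,S_{h-1},S)\in\K$ with $x_i\in S_i$ for all $i<h$. Call step~$h$ \emph{cheap} if $c(\F_h)\le\Lambda$. This event is determined by $x_1,\dots,x_{h-1}$.

The expectation of $c(\F_h)$ is at most the total cost of the length-$h$ sequences in~$\K$. Hence, the expected number of steps that are not cheap is at most $c(\K)/\Lambda$. By Markov's inequality,
\begin{equation}\label{eq:few}
\Pr[\text{fewer than $H/2$ steps are cheap}]\le\frac{2\,c(\K)}{\Lambda H}.
\end{equation}
For $0\le h\le H$, define
\[
\Phi_h:=\sum_{(S_1,\dots,S_H)\in\K}\ \prod_{i\le h}\mathbf 1[x_i\in S_i]\ \prod_{i>h}c(S_i).
\]
Then $\Phi_0\le c(\K)$, and $\Phi_H\ge1$ whenever $x$ is covered. For fixed $x_1,\dots,x_{h-1}$, consider $\Phi_h$ as a function of~$x_h$. Its mean is $\Phi_{h-1}$. Since $\K$ is closed under prefixes, it is a nonnegative combination of the indicator functions of the sets in~$\F_h$. Thus, the conditional expectation of $\sqrt{\Phi_h}$ is at most $\sqrt{\Phi_{h-1}}$ in every step. By Lemma~\ref{lem:sets}(ii), it is at most $\sqrt{(1-\kappa)\Phi_{h-1}}$ in a cheap step.

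Let $k_h$ be the number of cheap steps among the first~$h$. We have shown that $(1-\kappa)^{-k_h/2}\sqrt{\Phi_h}$ is a supermartingale. By Markov's inequality and the choice of~$H$,
\[
\Pr[\Phi_H\ge1\text{ and }k_H\ge H/2]\le e^{-\kappa H/4}\sqrt{c(\K)}\le\frac1\Lambda\sqrt{\frac{c(\K)}H}\le\frac1\Lambda\Bigl(1+\frac{c(\K)}H\Bigr).
\]
Adding~\eqref{eq:few} proves the lemma.
\end{proof}

\subsection{The Recursive Construction}

A tree instance has no budget that could limit the cost of a plan. We create one by placing smaller instances along the paths of the tree: keeping a path free then means giving up the jobs of these instances. Doing so once is not enough, because a solution could ignore either the outer or the inner jobs and lose only half of the weight. We therefore nest many levels, all of the same total weight. We use the parameters
\[
Q:=\sum_{h=1}^Hr^h,\qquad\eta:=\frac HQ\le\frac12,\qquad L:=\lceil1/\eta\rceil,\qquad q:=\Lambda L,\qquad M:=qQ.
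\]

\paragraph{The Trees.}
We define tree instances $\T_0,\dots,\T_L$, each with a random walk from the root to a leaf. The instance $\T_0$ is a single node and has no candidates. For $i\ge1$, the tree~$\T_i$ is the tree of all possible courses of the following walk.
\begin{enumerate}
\item For $h=1,\dots,H$, the walk performs \emph{stage}~$h$. First, it chooses $S_h\in\Sets$ with probability $c(S_h)/r$ and moves to a corresponding child. Then it traverses $qr^h$ copies of~$\T_{i-1}$, one after the other. Each time, the current node is the root of a new copy, and the walk runs through this copy to one of its leaves, independently of all earlier choices.
\item The walk chooses $x\in S_1\times\dots\times S_H$ uniformly and moves to a corresponding child, which is a leaf of~$\T_i$.
\end{enumerate}
Every walk traverses exactly one copy at each of $M$~\emph{positions}, and all leaves have the same depth. Let $P(y)$ be the probability that the walk visits the node~$y$.

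A leaf of~$\T_i$ is described by a triple $(\sigma,\omega,x)$. Here, $\sigma=(S_1,\dots,S_H)$, and $\omega$ is the sequence of the $M$~leaves of~$\T_{i-1}$ at which the walk left the copies. Note that $\omega$ is independent of~$\sigma$. The leaf is reached with probability $\Pr[\omega]\,(r|X|)^{-H}$.

\paragraph{The Candidates.}
The instance $\T_i$ has two kinds of candidates.
\begin{enumerate}
\item Each leaf $z=(\sigma,\omega,x)$ is an \emph{outer} candidate with reach~1, color $(\omega,x)$, and weight $\Pr[\omega]\,|X|^{-H}=r^HP(z)$.
\item Each copy~$C$ of~$\T_{i-1}$ keeps its candidates. If $y$ is its root, then we let $P(C):=P(y)$, increase all reaches by $\dep(y)$, and multiply all weights by $P(C)/M$. The colors of~$C$ are renamed so that they occur nowhere else.
\end{enumerate}
The root of a copy is not one of the candidates of that copy, and the reach of each of these candidates exceeds the depth of that root. Hence, candidates of different copies are never in conflict. An outer candidate is in conflict with all candidates above it.

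For a set~$Z$ of candidates, let $\hit(Z)$ be the probability that the walk visits a node of~$Z$. For a copy~$C$, let $Z_C$ be the set of those candidates of~$C$ that are in~$Z$, regarded as a set of candidates of~$\T_{i-1}$. Thus, $C$ contributes $w(Z_C)P(C)/M$ to~$w(Z)$. We first observe that a set that is rarely hit is light.

\begin{observation}\label{obs:hit}
Every set~$Z$ of candidates of~$\T_i$ has $w(Z)\le i\,r^H\hit(Z)$.
\end{observation}

\begin{proof}
This is trivial for $i=0$. For $i\ge1$, the outer candidates in~$Z$ are leaves and thus weigh at most $r^H\hit(Z)$ in total. For each of the $M$~positions, the sum of $P(C)\hit(Z_C)$ over the copies~$C$ at this position is at most $\hit(Z)$. By induction, these copies contribute at most $(i-1)r^H\hit(Z)/M$.
\end{proof}

\noindent The next two lemmas establish the gap.

\begin{lemma}\label{lem:yes}
If $\phi$ is satisfiable, then $\opt(\T_L)\ge1/(2\eta)$.
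\end{lemma}

\begin{proof}
In $\T_i$, select all outer candidates $(\sigma,\omega,x)$ for which $\sigma$ is a sequence over~$\F^*$. Since $\F^*$ partitions~$X$, this selects each pair $(\omega,x)$ with $x\in X^H$ exactly once and has total weight one.

Call a copy in stage~$h$ \emph{reserved} if the choices $S_1,\dots,S_h$ that lead to it all belong to~$\F^*$. Only reserved copies lie above the selected leaves. Hence, we can add an optimal solution in every other copy. Since $c(\F^*)=1$, the walk is in a reserved copy with probability $r^{-h}$ at each position of stage~$h$. Therefore,
\[
\opt(\T_i)\ge1+\frac1M\sum_{h=1}^Hqr^h(1-r^{-h})\opt(\T_{i-1})=1+(1-\eta)\opt(\T_{i-1}).
\]
It follows that $\opt(\T_L)\ge(1-(1-\eta)^L)/\eta\ge(1-1/e)/\eta$.
\end{proof}

\begin{lemma}\label{lem:no}
If $\phi$ is unsatisfiable, then $\opt(\T_L)\le7/(\Lambda\eta)$.
\end{lemma}

\begin{proof}
We show by induction that
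\[
\opt(\T_i)\le\nu_i:=\frac3{\Lambda\eta}+\frac{2i}\Lambda.
\]
This suffices since $L\le2/\eta$. The case $i=0$ is trivial. Let $i\ge1$ and let $Z$ be a colorful independent set in~$\T_i$. Let $p_h$ be the probability that the walk avoids~$Z$ up to and including the last node of stage~$h$, and let $\Gamma:=\sum_{h=1}^Hr^hp_h$. Call a copy \emph{clean} if the path from the root of~$\T_i$ to the root of the copy, including both ends, avoids~$Z$. We split $w(Z)$ into three parts.

\emph{Outer candidates.} For each~$\omega$, let $\K_\omega$ be the set of all sequences $(S_1,\dots,S_h)$, $h\in[H]$, such that the walk determined by these choices and by~$\omega$ avoids~$Z$ through the end of stage~$h$. Then $\K_\omega$ is a plan. The walk chooses a given length-$h$ sequence~$\sigma$ with probability $c(\sigma)/r^h$, independently of~$\omega$. Hence, $\E_\omega[c(\K_\omega)]=\Gamma$.

If $(\sigma,\omega,x)\in Z$, then $\sigma\in\K_\omega$ because $Z$ is independent, and so $\K_\omega$ covers~$x$. Since $Z$ is colorful, each pair $(\omega,x)$ occurs at most once. By Lemma~\ref{lem:plan}, the outer candidates in~$Z$ weigh at most
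\[
\E_\omega[\cov(\K_\omega)]\le\frac1\Lambda+\frac{3\Gamma}{\Lambda H}.
\]

\emph{Copies that are not clean.} Each $Z_C$ is a colorful independent set in~$\T_{i-1}$ and thus weighs at most~$\nu_{i-1}$. At a position of stage~$h$, the walk enters a copy that is not clean with probability at most $1-p_h$. These copies therefore contribute at most
\[
\frac1M\sum_{h=1}^Hqr^h(1-p_h)\,\nu_{i-1}=\Bigl(1-\frac\Gamma Q\Bigr)\nu_{i-1}.
\]

\emph{Clean copies.} For a clean copy~$C$, the product $P(C)\hit(Z_C)$ is the probability that the \emph{first} node of~$Z$ on the walk is a candidate of~$C$. These events are pairwise disjoint, also for copies at different positions. By Observation~\ref{obs:hit}, the clean copies contribute at most
\[
\frac{Lr^H}M\sum_{C\text{ clean}}P(C)\hit(Z_C)\le\frac{Lr^H}{\Lambda LQ}\le\frac1\Lambda.
\]

Summing up the three parts gives
\[
w(Z)\le\nu_{i-1}+\frac2\Lambda+\frac\Gamma Q\Bigl(\frac3{\Lambda\eta}-\nu_{i-1}\Bigr)\le\nu_i.\qedhere
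\]
\end{proof}

\noindent It remains to bound the size of the construction.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Lemma~\ref{lem:embed} to~$\T_L$. By Lemmas~\ref{lem:yes} and~\ref{lem:no}, an approximation with ratio less than $\Lambda/14$ for the resulting instance decides whether $\phi$ is satisfiable.

Since $r\le\poly(\Lambda)$ and $H\in O(\Lambda\log\Lambda)$, the numbers $Q$, $L$, and~$M$ are at most $2^{O(\Lambda\log^2\Lambda)}$. The depth~$D_i$ of~$\T_i$ satisfies $D_i=H+1+MD_{i-1}$, so $D:=D_L\le M^L$. Each node has at most $|\Sets|+|X|^H\le m^{\poly(\Lambda)}$ children. All weights are at most one and become integers when multiplied by $(r|X|)^DM^L$. Hence, the running time of the reduction, the number~$n$, and all numbers in the instance are at most $m^{g(\Lambda)}$, where
\[
g(\Lambda)=2^{2^{O(\Lambda\log^2\Lambda)}}.
\]
For constant~$\Lambda$, this is polynomial, which proves~(i).

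For~(ii), choose $\Lambda:=\lfloor\varepsilon\log\log\log m/(\log\log\log\log m)^2\rfloor$ with a sufficiently small constant $\varepsilon>0$. For large~$m$, we get $g(\Lambda)\le\log m$. Then $n\le m^{\log m}$ and $\log\log\log n\le1+\log\log\log m$. A ratio as in~(ii) is therefore in $o(\Lambda)$ and would solve \textsc{3-Sat} in $m^{O(\log m)}$~time.
\end{proof}

\section{An Approximation Algorithm}\label{sec:approx}

In this section, we complement Theorem~\ref{thm:hard} by the following upper bound.

\begin{theorem}\label{thm:approx}
\CJIS{} has a deterministic polynomial-time $O(\log\log n)$-approximation.
\end{theorem}

\noindent We may assume $\tau\le2n$: delete the slots that lie in no interval, and merge consecutive slots that lie in the same intervals, keeping their minimum capacity. Let $\lambda:=\lfloor\log\tau\rfloor+1$. As in the earlier algorithms, we treat small and large intervals separately.

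\subsection{Small Intervals}

A constant ratio for small intervals is known \citep{CCGRS14}. We give a short argument for completeness.

\begin{lemma}\label{lem:small}
If all intervals are small, then there is a polynomial-time 80-approximation.
\end{lemma}

\begin{proof}
Let class~$i$ consist of the intervals with $2^i\le b(v)<2^{i+1}$. Their demands are less than $2^{i-2}$. Call a set \emph{modest} if, for each~$i$, its class-$i$ intervals have total demand at most $2^{i-1}$ in every slot. Modest sets are feasible, since only classes with $2^i\le\cp(t)$ use the slot~$t$. After giving each class its own copy of the time horizon and scaling its demands, Lemma~\ref{lem:uniform} approximates the heaviest colorful modest set within a factor of five.

It remains to split any feasible set into 16~modest sets. Its class-$i$ intervals that contain a slot~$t$ and have $t(v)\le t$ all pass through the last of their slots~$t(v)$. Hence, their total demand is less than $2^{i+1}$. By symmetry, the total class-$i$ demand in~$t$ is less than $2^{i+2}$. Now distribute the intervals by increasing start slots, each into any of 16~sets that stays modest. If this failed for a class-$i$ interval~$v$, then each set would have class-$i$ demand more than $2^{i-2}$ in the slot~$v_s$, a contradiction.
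\end{proof}

\subsection{Large Intervals}

Now assume that all intervals are large. Like \citet{GIU15}, we use a linear program for colorful sets of disjoint rectangles:
\begin{equation}\tag{LP}\label{lp}
\begin{aligned}
\text{maximize }\sum_{v\in V}w(v)x_v\quad\text{subject to}\quad
&x(\{v:p\in R(v)\})\le1&&\text{for all points }p,\\
&x(\{v:\col(v)=j\})\le1&&\text{for all colors }j,\\
&x\ge0.
\end{aligned}
\end{equation}
Only the points $(t,b(v))$ with $t\in[\tau]$ and $v\in V$ are needed, so \eqref{lp} has polynomial size. By Observation~\ref{obs:rect}(ii), its value is at least $1/16$ of the optimum. Fix an optimal solution~$x$ of~\eqref{lp}. We call $x(U)$ the \emph{mass} of a set~$U$.

We use the usual distinction between corner intersections and crossings of rectangles \citep{LNO04}.

\begin{definition}
We write $v\prec u$ if $I(u)\subsetneq I(v)$ and $Y(v)\subseteq Y(u)\setminus\{b(u)\}$. In this case, $u$ and~$v$ form a \emph{crossing pair}.

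A set $U\subseteq V$ is \emph{$\Delta$-sparse} if the crossing pairs within~$U$ can be oriented so that the out-neighbors of each interval have mass at most~$\Delta$.
\end{definition}

\noindent The relation~$\prec$ is a strict partial order. If two rectangles intersect and do not form a crossing pair, then one contains a corner of the other. Such intersections are easy to handle using Lemma~\ref{lem:flr}, so the task is to control the crossings. We do so in two steps. The first one exploits that all rectangles touch the capacity curve.

\begin{lemma}\label{lem:four}
In polynomial time, $V$ can be partitioned into four $4\lambda$-sparse sets.
\end{lemma}

\begin{proof}
For $v\in V$, let $J(v)\supseteq I(v)$ be the maximal run of slots whose capacities exceed $b(v)-d(v)$. Define the two \emph{arms}
\[
f(v):=v_e-t(v)\qquad\text{and}\qquad g(v):=t(v)-\min J(v).
\]
We claim that, for every slot~$t$,
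\begin{equation}\label{eq:arms}
x\bigl(\{v:1\le|t(v)-t|\le\min\{f(v),g(v)\}\}\bigr)\le2\lambda.
\end{equation}
To see this, fix $k\in\{0,\dots,\lambda-1\}$ and one side of~$t$. Let $A$ be the run of slots on that side whose distance from~$t$ lies in $[2^k,2^{k+1})$, and assume that $A$ is nonempty. Let $y$ be the minimum capacity in~$A$. Consider an interval~$v$ counted in~\eqref{eq:arms} with $t(v)\in A$. Both of its arms are at least $2^k\ge|A|$. Hence, $\max A\in I(v)$ and $A\subseteq J(v)$, which gives $b(v)-d(v)<y\le b(v)$. Thus, the rectangles of all these intervals contain the point $(\max A,y)$, and their mass is at most one. Summing over $k$ and both sides proves~\eqref{eq:arms}.

Now let $v\prec u$. Then $b(v)<b(u)$, so $t(v)\ne t(u)$. Assume first that $t(v)<t(u)$. We have $t(u)\in I(v)$. Moreover, all capacities in $I(v)$ are at least $b(v)>b(u)-d(u)$, so $t(v)\in I(v)\subseteq J(u)$. It follows that
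\[
t(u)-t(v)\le f(v)\qquad\text{and}\qquad t(u)-t(v)\le g(u).
\]
Split $V$ according to whether $f\ge g$, and assume that $u$ and~$v$ are in the same part. If $f\ge g$ in this part, then both arms of~$u$ are at least $t(u)-t(v)$, and we orient the pair towards~$u$. Otherwise, both arms of~$v$ are at least $t(u)-t(v)$, and we orient it towards~$v$. By~\eqref{eq:arms}, each interval obtains out-neighbors of mass at most~$2\lambda$.

Pairs with $t(v)>t(u)$ are handled by the same argument with time reversed. This gives a second split of~$V$ and further out-neighbors of mass at most~$2\lambda$. The common refinement of the two splits is the desired partition.
\end{proof}

\noindent The second step makes the sparsity constant. It works for arbitrary rectangles.

\begin{lemma}\label{lem:peel}
For $\Delta\ge1$, a $\Delta$-sparse set~$U$ can be partitioned in polynomial time into at most $2(\log\Delta+3)$ sets that are $1$-sparse.
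\end{lemma}

\begin{proof}
For $z\in U$, let
\[
m^-(z):=x(\{v\in U:v\prec z\})\qquad\text{and}\qquad m^+(z):=x(\{u\in U:z\prec u\}).
\]
By transitivity, each~$v$ in the first set forms a crossing pair with each~$u$ in the second. Summing $x_ux_v$ over these pairs and counting each pair at its tail gives
\[
m^-(z)\,m^+(z)\le\Delta\bigl(m^-(z)+m^+(z)\bigr).
\]
Hence, $\min\{m^-(z),m^+(z)\}\le2\Delta$.

Partition the intervals with $m^-(z)\le2\Delta$ into the class~$U_0$, where $m^-(z)<1$, and the classes~$U_i$ for $i\ge1$, where $2^{i-1}\le m^-(z)<2^i$. These are at most $\log\Delta+3$ classes. Within a class, orient each pair $v\prec z$ towards~$v$. Then $U_0$ is 1-sparse by definition.

Let $i\ge1$ and let $v,v'\in U_i$ be out-neighbors of $z\in U_i$. If $Y(v)$ and $Y(v')$ were disjoint, then $v$ and~$v'$ would have no common predecessor under~$\prec$. This would give $m^-(z)\ge m^-(v)+m^-(v')\ge2^i$, a contradiction. Thus, the ranges $Y(v)$ of the out-neighbors of~$z$ intersect pairwise and hence have a common element~$y$. Their rectangles all contain the point $(t(z),y)$, so their mass is at most one.

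The remaining intervals have $m^+(z)\le2\Delta$. We classify them by~$m^+$ in the same way and orient each pair $z\prec u$ towards~$u$. By the same argument, the sets $I(u)$ of the out-neighbors of~$z$ in a class with $i\ge1$ have a common slot~$t$. Their rectangles all contain the point $(t,b(z))$.
\end{proof}

\noindent With these two lemmas, we can prove the approximation ratio.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
By Lemmas~\ref{lem:four} and~\ref{lem:peel}, the large intervals can be partitioned into at most $8(\log\lambda+5)$ sets that are 1-sparse. Choose the set~$U$ that maximizes $\sum_{v\in U}w(v)x_v$. Consider the graph on~$U$ in which two intervals are adjacent if their rectangles intersect or their colors agree. We orient its edges as follows.
\begin{itemize}
\item Crossing pairs are oriented as in the definition of 1-sparseness.
\item Any other pair of intersecting rectangles is oriented away from a rectangle that has a corner in the other one.
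\item The remaining edges join intervals of equal color and are oriented arbitrarily.
\end{itemize}
By the constraints of~\eqref{lp}, each interval together with its out-neighbors has mass at most $1+4+1=6$. Lemma~\ref{lem:flr} yields an independent set of weight at least $\sum_{v\in U}w(v)x_v/12$. This set is colorful, and it is feasible by Observation~\ref{obs:rect}(i). It approximates the best solution among the large intervals within a factor of $16\cdot12\cdot8(\log\lambda+5)\in O(\log\log n)$.

Finally, we apply Lemma~\ref{lem:small} to the small intervals and return the heavier of the two solutions. Either the small or the large intervals carry at least half of the weight of an optimal solution, so the theorem follows.
\end{proof}

\noindent \citet{CW21} obtain the ratio $O(\log\log n)$ for arbitrary rectangles without colors. Their algorithm does not take colors into account, and ours does not use it.

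\subsection{Limits of the Linear Program}

A simplified version of the construction from Section~\ref{sec:hard} shows that no rounding of~\eqref{lp} can do much better.

\begin{proposition}\label{prop:gap}
The integrality gap of~\eqref{lp} is $\Omega(\log\log n/\log\log\log n)$ for infinitely many~$n$.
\end{proposition}

\begin{proof}
Let $L\ge2$ be arbitrary, let $M:=L^3$, and let $\T_0'$ be a single node. The walk in~$\T_i'$ traverses $M$~copies of~$\T_{i-1}'$ and then moves to one of $L$~children, chosen uniformly. Each leaf~$z$ is an outer candidate with reach~1 and weight $L\cdot P(z)$. Two leaves have the same color if and only if they are siblings. The copies are treated as in Section~\ref{sec:hard}. By induction, the colors of~$\T_i'$ have total weight~$i$. As in Observation~\ref{obs:hit}, we have $w(Z)\le iL\hit(Z)$.

We show $\opt(\T_i')\le1+i/L$ by induction. Let $Z$ be a colorful independent set, and let $p$ be the probability that the walk avoids~$Z$ before its last step. Split $w(Z)$ as in the proof of Lemma~\ref{lem:no}. The outer candidates contribute at most~$p$. The copies that are not clean contribute at most $(1-p)(1+(i-1)/L)$. The clean copies contribute at most $L^2/M=1/L$. This proves the claim, so $\opt(\T_L')\le2$.

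Apply Lemma~\ref{lem:embed} to~$\T_L'$ and list the usable intervals explicitly. They are all large. We claim that assigning $1/L$ to each of them solves~\eqref{lp}. Each color has exactly $L$~candidates. By Lemma~\ref{lem:embed}(ii), candidates whose rectangles share a point lie on one root-leaf path, and their ranges $[a(z),\dep(z)]$ share an element. For each $i\in[L]$, the outer candidates of the copies of~$\T_i'$ along this path have pairwise disjoint ranges. Hence, each point lies in at most $L$~rectangles, which proves the claim.

This solution has value~$L$, so the gap is at least $L/2$. The tree has depth at most~$M^L$ and at most $L$~children per node. Thus, $\log\log n\in O(L\log L)$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that a choice between execution intervals and a varying capacity, each of which permits a constant approximation ratio, together rule one out. At the same time, the achievable ratio grows at most doubly logarithmically.

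The exact growth, between $(\log\log\log n)^{1-o(1)}$ and $O(\log\log n)$, remains open. By Proposition~\ref{prop:gap}, a substantially better algorithm needs a stronger upper bound on the optimum than~\eqref{lp}. In our hard instances, the number of usable intervals per job grows with the gap. It would therefore also be of interest to determine the best ratio as a function of this parameter.

\end{document}
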